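\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Trop}{\operatorname{Trop}}
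\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Quantum Cluster Algebras from Curves in Symplectic Groupoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We recover the quantization of a cluster variety from its symplectic groupoid.
For every skew-symmetrizable exchange matrix, the trace of a product of quantum theta functions is a signed count of real rational curves in a source fiber of the symplectic double, taken over a generic point far out in the positive locus.
Each curve is weighted by its prequantum holonomy $e^{i\Area/\hbar}$.
The curves, their signs and their areas do not depend on a cluster chart.

A variant of the count gives all structure constants and all Laurent coefficients of quantum theta functions.
This is a quantum Frobenius structure theorem in arbitrary dimension, of the kind proposed by Mandel.
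\end{abstract}
\maketitle

\section{Introduction}
Weinstein's program \cite{Wei91} asks that the quantization of a Poisson manifold be read off from its symplectic groupoid.
In the basic examples the resulting product is an integral over triangles, each weighted by $e^{i\Area/\hbar}$ \cite{Wei94}.
Li and Rupel \cite{LR20} proposed cluster varieties as a test of this program.
Building on the symplectic double of Fock and Goncharov \cite{FG09}, they constructed the groupoid charts and their mutations, and left the quantization open.
A single chart leads to a quantum torus.
The difficulty lies in passing between charts, which the known quantizations \cite{BZ05,FG09} do by prescribing quantum mutation rules.

In this paper we obtain the quantum algebra from the classical groupoid, with no such prescription.
A source fiber of the symplectic double has a natural complexification.
We consider real rational curves $f$ in it which pass through the unit, have $s$ real punctures with contact orders $2p_1,\ldots,2p_s$, and send the rest of the real line into the positive locus.
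The real part of such a curve encloses a symplectic area.
Our main result, Theorem~\ref{thm:main}, gives
\begin{equation}\label{eq:intro}
 \Tr(\vartheta_{p_1}\cdots\vartheta_{p_s})=\sum_f\sgn(f)\,e^{i\Area(f)/\hbar},\qquad q=e^{4\pi^2i/\hbar},
\end{equation}
when the base point of the fiber is generic and far out.
The $\vartheta_p$ are the quantum theta functions of the Langlands dual cluster variety, and $q$ is the modular dual parameter of \cite{FG09}.
These traces determine the multiplication, and the right side involves no choice of seed.
The exchange matrix is arbitrary: we assume no acyclicity, affineness or reddening sequence.

The classical counterpart of \eqref{eq:intro} is the Frobenius structure conjecture of Gross, Hacking and Keel, proved for cluster varieties by Mandel \cite{Man21b} and for affine log Calabi--Yau varieties containing a torus by Keel and Yu \cite{KY23}.
For surfaces there are quantum versions using curves of higher genus \cite{Bou20,KSU25}.
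The idea of weighting a real curve by its logarithmic area is due to Mikhalkin \cite{Mik17}, and Blomme \cite{Blo21} extended it to toric varieties of any dimension.
Mandel \cite{Man21a} expressed quantum theta functions by tropical counts.
He proposed there that these should equal signed counts of disks with boundary on the positive real locus, weighted by area, and announced work toward this; see also the introduction of \cite{DM21}.
We have not found a proof in the literature.
A different approach, through coisotropic branes at roots of unity, appears in \cite{SY26}.

We begin in Section~\ref{sec:background} with the source fibers and the quantum theta functions.
In Section~\ref{sec:curves} we define positive curves, show that their signs and areas are invariant under mutation, and state the theorem.
The proof occupies Section~\ref{sec:count}.
The curves meet the divisors where cluster variables vanish at non-real points, and we treat these points as interacting particles in the upper half-plane.
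The count is then a degree, which we compute in a tropical limit.
The quantum dilogarithm comes out of this computation: its denominators arise from summing over branches of a logarithm, and its signs from the requirement that the particles be distinct.

We do not claim that the count is the same over every point of the positive locus.
We treat ordinary rather than generalized exchange relations, and we do not construct polarizations or Hilbert spaces.
\bigskip

The following notation is used throughout.
\begin{itemize}
 \item $B$ is an $n\times n$ integer matrix and $d_1,\ldots,d_n$ are positive rationals with $d_kB_{kl}=-d_lB_{lk}$.
 \item $N=\ZZ^n$ has basis $e_k$ and the skew form $\Omega(e_l,e_k)=B_{lk}/d_k$. The cone of non-negative vectors is $N^+$.
 \item $M=\operatorname{Hom}(N,\RR)$ and $v(\gamma)=\Omega(\,\cdot\,,\gamma)\in M$.
 \item A real vector is \emph{generic} if its coordinates are linearly independent over $\QQ$.
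 \item $L$ is a positive integer such that all $1/d_k$ lie in $\frac2L\ZZ$.
 \item $[b]_+=\max(b,0)$ and $[m]_q=q^{m/2}-q^{-m/2}$. Real exponents of $q$ are allowed.
 \item $\HH$ is the open upper half-plane.
\end{itemize}

\section{Cluster groupoids and quantum theta functions}\label{sec:background}

\subsection{Source fibers of the symplectic double}
The positive cluster $\cX$-manifold is $\RR_{>0}^n$ with $\{y_k,y_l\}=d_kB_{kl}y_ky_l$.
Its symplectic double \cite{FG09,LR20} is a symplectic groupoid with coordinates $(t,y)$, and we set $x_k=t_k^{d_k}$.
The source of $(x,y)$ is $y$, the unit $1_y$ is given by $x_1=\cdots=x_n=1$, and the target has coordinates
\[\hat y_k=y_k\prod_lx_l^{B_{lk}}.\]
The groupoid mutation in direction $k$ from \cite{LR20} fixes $x_l$ for $l\ne k$ and is otherwise given by
\begin{equation}\label{eq:mutation}
 x_k'=x_k^{-1}\,\frac{1+\hat y_k}{1+y_k}\prod_lx_l^{[-B_{lk}]_+},\qquad y_k'=y_k^{-1},\qquad y_l'=y_ly_k^{[B_{kl}]_+}(1+y_k)^{-B_{kl}}.
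\end{equation}
The $\hat y_l$ transform by the same rule as the $y_l$.

On the source fiber $\cF_y^+\cong\RR_{>0}^n$ over $y$, the symplectic form restricts to the mutation-invariant form
\[\omega=\tfrac12\sum_{l,k}\Omega(e_l,e_k)\,d\log x_l\wedge d\log x_k.\]
A loop in $\cF_y^+$ encloses a well-defined area, and $e^{i\Area/\hbar}$ is the holonomy of the prequantum connection around it.
Let $\cF_y$ be the complex variety glued from the tori $(\CC^\times)^n$ of all seeds by \eqref{eq:mutation}.
Up to rescaling the cluster variables by positive constants, it is the fiber over $y$ of the cluster variety $\cA_{\rm prin}$ with principal coefficients \cite[Theorem 3.7]{FZ07}.

\subsection{Quantum theta functions}
We recall the quantum version \cite{Man21a,DM21} of the construction in \cite{GHKK18}.
Consider the quantum torus
\[X^pX^{p'}=q^{\Omega(p,p')/2}X^{p+p'},\qquad p,p'\in N,\]
over $\QQ(q^{1/L})$, completed along $N^+$.
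It belongs to the Langlands dual matrix $-B^T$, with symmetrizers $1/d_k$.

A \emph{wall} is a rational cone of codimension one in $\gamma^\perp\subset M$, for a primitive $\gamma\in N^+$, together with a series $g$ in the positive powers of $X^\gamma$.
Crossing it from the side where $\gamma$ is positive acts by conjugation with $\exp g$.
The wall is \emph{incoming} if it contains $v(\gamma)$.
Up to equivalence there is a unique consistent scattering diagram whose incoming walls are the hyperplanes $e_k^\perp$ with
\begin{equation}\label{eq:dilog}
 g=\sum_{m\ge1}\frac{(-1)^{m-1}}{m\,[m/d_k]_q}X^{me_k}.
\end{equation}
Here $\exp g$ is the quantum dilogarithm.

A \emph{broken line} comes from infinity carrying $X^p$.
It has velocity $-v(p')$ while it carries a multiple of $X^{p'}$, and at a wall it replaces its monomial by one term of the image of that monomial.
For generic $\theta\in M$, the series $\vartheta_{p,\theta}$ is the sum of the final monomials of the broken lines ending at $\theta$.
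The series for different $\theta$ are related by wall-crossing, so they are expansions of one element $\vartheta_p$.
The coefficient of $\vartheta_r$ in a product of theta functions is the coefficient of $X^r$ in its expansion at a generic point close to $v(r)$.
The \emph{trace} $\Tr$ is the coefficient of $X^0$, which is the same for all $\theta$.

\begin{remark}
Frozen indices are included by keeping only the terms $X^{p+c}$ of $\vartheta_p$ with $c$ supported on the unfrozen ones.
The algebras of \cite{BZ05} are included as well.
Given a compatible pair $(\tilde B,\Lambda)$, pull $\Lambda$ back along $\ZZ^n\oplus\ZZ^m\to\ZZ^m$, $(\gamma,\mu)\mapsto\tilde B\gamma+\mu$, and freeze the second summand.
In the skew-symmetric case the theta functions contain all quantum cluster monomials \cite{DM21}.
\end{remark}

From now on we fix $p_1,\ldots,p_s\in N$ and a \emph{degree} $c=\sum_kc_ke_k\in N^+$, and put $r=p_1+\cdots+p_s+c$.
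The elements of $J=\{1,\ldots,s\}$ are called \emph{punctures}, and puncture $j$ has charge $\gamma_j=p_j$.

\begin{definition}
A \emph{system} of degree $c$ is a finite set $A$ of \emph{particles} with charges $\gamma_a=m_ae_{k(a)}$, $m_a\ge1$, whose sum is $c$.
We call $k(a)$ the \emph{type} of $a$ and put $\delta_a=m_a/d_{k(a)}$.
For $S\subset A\sqcup J$ we write $\gamma_S=\sum_{b\in S}\gamma_b$.
\end{definition}

Note that $\Omega(\gamma,\gamma_a)\in\delta_a\ZZ$ for all $\gamma\in N$.

Consider a forest of $s$ rooted binary trees with leaf set $A\sqcup J$, where the $j$-th tree contains puncture $j$.
We identify each vertex with the set of leaves below it, and reserve the word \emph{vertex} for non-leaves.
A vertex $S$ has children $S',S''$, and we require $m_S:=|\Omega(\gamma_{S'},\gamma_{S''})|\ne0$.
Write $C^*$ for the sibling of a child $C$.
For $\eta\in\RR^A$ consider the equations
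\begin{equation}\label{eq:tropical}
 \eta_a=\sum_{S\ni a}\Omega(\gamma_{C^*},\gamma_a)\,\tau_S\qquad(a\in A),
\end{equation}
where $C$ is the child of $S$ containing $a$.
Summing them over a puncture-free child of $S$ determines $\tau_S$ from the values at the ancestors of $S$.
Hence they have a unique solution.

\begin{definition}
The forest is a \emph{tropical curve} for $\eta$ if the $\tau_S$ are positive and increase strictly from parent to child.
Its weight is $q^{\frac12\sum_{j<j'}\Omega(r_j,r_{j'})}\prod_S[m_S]_q$, where $r_j$ is the total charge of the $j$-th tree.
We write $\Trop(A,\eta)$ for the sum of the weights of all tropical curves for $\eta$.
\end{definition}

The next result is Mandel's tropical formula, which rests on the perturbation method of \cite{GPS10}.
We recall the argument in our conventions.

\begin{proposition}[{\cite[\S3]{Man21a}, \cite[\S4]{CM20}}]\label{prop:mandel}
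Let $\theta\in M$ be generic.
For each system $A$ of degree $c$, choose a generic $\theta_A\in\RR^A$ sufficiently close to $(\theta(\gamma_a))_a$.
Then the coefficient of $X^r$ in $\vartheta_{p_1,\theta}\cdots\vartheta_{p_s,\theta}$ is
\[\sum_A\frac{\Trop(A,\theta_A)}{|\Aut A|}\prod_{a\in A}\frac{(-1)^{m_a-1}}{m_a[\delta_a]_q},\]
where the sum runs over isomorphism classes of systems.
\end{proposition}
\begin{proof}
Distributing the particles among the trees reduces us to $s=1$.
The coefficient is a polynomial in the coefficients of the series \eqref{eq:dilog}.
Let $\fD_u$ be the diagram in which $e_k^\perp$ carries instead $\sum_{k(a)=k}u_aX^{\gamma_a}$, with $u_a^2=0$.
By polarization, we must show that $\prod_au_a\,X^r$ has coefficient $\Trop(A,\theta_A)$ in the theta function of $\fD_u$.

Let $\fD_A$ be the consistent diagram in $\RR^A$ whose incoming walls are the coordinate hyperplanes, carrying $u_aX^{\gamma_a}$.
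Pull it back along $\xi\mapsto(\xi(\gamma_a)-\theta(\gamma_a))_a+\theta_A$.
The result is a consistent affine diagram in $M$, and its asymptotic diagram has the same incoming walls as $\fD_u$.
So the asymptotic diagram is equivalent to $\fD_u$.
A broken line ending at the generic point $\theta$ avoids joints, and each wall it crosses is replaced by commuting parallel walls with the same product.
We may therefore use the broken lines of $\fD_A$ ending at $\theta_A$.

For $S\subset A$, let $b_S(\xi)$ be the coefficient of $\prod_{a\in S}u_a\,X^{\gamma_S}$ on the wall at a general point $\xi\in S^\perp$.
It is $1$ if $|S|=1$.
Otherwise it vanishes far along the ray $\xi+\RR_{\ge0}v(\gamma_S)$.
By consistency, it drops by $[m_S]_qb_{S'}b_{S''}$ where this ray crosses $S'^\perp\cap S''^\perp$ with $S=S'\sqcup S''$.
Thus $b_S$ is a sum over binary trees.
A broken line with exponent $p'$ that bends at this wall gains the factor $[\,|\Omega(\gamma_S,p')|\,]_q\,b_S$.
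Attaching the trees to the broken line gives the tropical curves with their weights.
\end{proof}

\section{Positive curves in the source fibers}\label{sec:curves}

Fix real numbers $z_1<\cdots<z_s$ and a radius $\rho>\max_j|z_j|$.
Write $p_j=\sum_kp_{jk}e_k$.

\begin{definition}
A \emph{positive curve} over $y$ is a morphism $f:\CC\setminus\{z_1,\ldots,z_s\}\to\cF_y$ such that
\begin{equation}\label{eq:curve}
 x_k(f(z))=Q_k(z)\bar Q_k(z)\prod_j(z-z_j)^{2p_{jk}},
\end{equation}
where $Q_k$ is monic of degree $c_k$ with all roots in $\HH$, and $\bar Q_k$ has the conjugate coefficients.
The curve is \emph{bounded} if all these roots have modulus less than $\rho$.
\end{definition}

For $r=0$ this says that $f$ maps $\RR\setminus\{z_j\}$ into $\cF_y^+$, has orders $2p_j$ at $z_j$, and satisfies $f(\infty)=1_y$.

Let $A_c$ be the system with $c_k$ particles of charge $e_k$.
We label the roots of the $Q_k$ as $w_a$ with $a\in A_c$, and put $w_j=z_j$ for $j\in J$.
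We regard $\hat y_k$ as a function of $z$ through \eqref{eq:curve}, and set
\[\Phi(w)=\big(1+\hat y_{k(a)}(w_a)\big)_{a\in A_c}.\]
A curve is \emph{transverse} in a seed if the product of the cluster variables of that seed has only simple zeros away from the punctures, and $x_k'\ne0$ at each zero of $x_k$.
The roots of a curve transverse in the initial seed satisfy $\Phi(w)=0$.
Call a tuple $(Q_k)$ \emph{admissible} if $Q_k$ and $Q_l$ are coprime whenever $B_{kl}\ne0$, and $1+\hat y_k$ vanishes at each root of $Q_k$ to at least its multiplicity.

\begin{lemma}\label{le:generic}
For almost every $y$, each positive curve is transverse in every seed, and its roots form a non-degenerate zero of $\Phi$.
Moreover, each admissible tuple defines a positive curve.
In particular, there are finitely many positive curves.
\end{lemma}
\begin{proof}
We use the standard argument for free rational curves.
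By a \emph{chart} we mean either a cluster torus of $\cA_{\rm prin}$ or one of the varieties
\[V_I=\Big\{x_kx_k'=(1+\hat y_k)\prod_lx_l^{[-B_{lk}]_+}\ \text{ for }k\in I\Big\}.\]
Here $B_{kl}=0$ for all $k,l\in I$, and all $y_l$ and the $x_l$ with $l\notin I$ are invertible.
Solving for $y_k$ shows that $V_I$ is smooth.
The form $\bigwedge_ld\log x_l\wedge d\log y_l$ extends to a nowhere vanishing form on every chart.
The torus $T=(\CC^\times)^n$ which rescales the $x_l$ and fixes the $\hat y_k$ acts on every chart.

The union of the torus of a seed and its $n$ neighbors in $\cA_{\rm prin}$ is independent of the seed up to codimension two \cite[Theorem 3.9]{GHK15}.
For the initial seed it also contains $V_I$ up to codimension two.
So for any seed, each chart maps into this union by an open immersion, away from a $T$-invariant closed set of codimension at least two.

Now allow $y\in(\CC^\times)^n$, and replace $Q_k\bar Q_k$ by any monic polynomial $P_k$ of degree $2c_k$ not vanishing at the punctures.
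Consider those curves which, near each point other than a puncture, extend holomorphically into some chart.
They include the positive curves and the admissible tuples.
Call such a curve \emph{bad} if it is not transverse in some seed, or if it is a degenerate solution of the equations $\hat y_k=-1$ at the roots of the $P_k$.
The bad curves form a countable union of constructible sets.
It suffices to show that none of these dominates the torus of parameters $y$.

Otherwise there is a holomorphic family $f_y$ of bad curves over an open set.
After shrinking it, the zeros of the $P_k$ move holomorphically with constant multiplicities, and each is served by a fixed chart.
Let $E$ be the vector bundle on $\mathbb P^1$ which near these zeros is the pullback of the tangent bundle of the chart, and which elsewhere is framed by $x_l\partial_{x_l}$ and $y_l\partial_{y_l}$.
The volume form trivializes $\det E$.
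Differentiating $g\cdot f_y$ in $g\in T$ and in $y$ gives $2n$ sections of $E$.
They form a basis at $\infty$, and hence everywhere.

It follows that $(g,y,z)\mapsto g\cdot f_y(z)$ is a submersion into the charts.
So for almost all $y$, the curve $f_y$ misses a given invariant set of codimension two and meets a given smooth invariant divisor transversally.
Thus $f_y$ is transverse in every seed.
A solution $\dot w$ of the linearized equations defines a section of $E$ vanishing at $\infty$, given by $\dot y=0$ and $\dot x_k/x_k=-\sum_{P_k(w)=0}\dot w/(z-w)$.
Since $E$ is trivial, $\dot w=0$.
So $f_y$ is not bad, a contradiction.
\end{proof}

\begin{definition}
For $y$ as in Lemma~\ref{le:generic}, the \emph{sign} $\sgn(f)$ is the sign of the real Jacobian of $\Phi$ at the roots of $f$.
To define the \emph{area}, remove from $\RR$ the intervals $|z-z_j|<\varepsilon$ and $|z|>1/\varepsilon$, and close up the image under $f$ by segments in the coordinates $\log x$.
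Then $\Area(f)$ is the limit as $\varepsilon\to0$ of the area enclosed by this loop.
The \emph{quantum index} is $\kappa(f)=\Area(f)/4\pi^2$.
\end{definition}

The closing segments have length $O(\varepsilon)$.
For $w,w'$ in the closed half-plane, not equal to the same real point, put
\[\sigma(w,w')=\frac1\pi\arg(w-\bar w')-\frac12\in\Big[-\frac12,\frac12\Big].\]
This function is skew-symmetric.

\begin{lemma}\label{le:area}
Summing over unordered pairs of distinct particles or punctures, we have
\begin{equation}\label{eq:kappa}
 \kappa=\sum_{\{a,b\}}\Omega(\gamma_a,\gamma_b)\,\sigma(w_a,w_b).
\end{equation}
\end{lemma}
\begin{proof}
On the real line $\log x=\sum_b\gamma_b\ell_b$ with $\ell_b=\log|z-w_b|^2$.
So the area is $\sum_{\{a,b\}}\Omega(\gamma_a,\gamma_b)\oint\ell_a\,d\ell_b$, and the closing segments contribute nothing in the limit.
The integral is twice the real part of the principal value of
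\[\int_\RR\log(z-\bar w_a)\Big(\frac1{z-w_b}+\frac1{z-\bar w_b}\Big)dz.\]
Close the contour by a large semicircle in $\HH$, taking half residues if $w_b$ is real.
This gives $\oint\ell_a\,d\ell_b=2\pi^2-4\pi\arg(w_b-\bar w_a)=4\pi^2\sigma(w_a,w_b)$.
\end{proof}

\begin{proposition}\label{prop:mutation}
Let $r=0$.
For almost every $y$, the set of positive curves, their signs and their areas do not depend on the initial seed, provided the $p_j$ are mutated by
\[p_{jk}'=-p_{jk}+\min\Big(\sum_l[B_{lk}]_+p_{jl},\ \sum_l[-B_{lk}]_+p_{jl}\Big).\]
\end{proposition}
\begin{proof}
Mutation preserves $\cF_y^+$ and $1_y$.
By positivity there is no cancellation in the exchange relation at $z_j$, which gives the rule for the orders.
Mutation preserves $\omega$ and is bi-Lipschitz in logarithmic coordinates, so it changes the area of the truncated loop by $O(\varepsilon^2)$.

It remains to treat the sign.
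By transversality in both seeds, the zeros of $1+\hat y_k$ in $\HH$ are simple and are exactly the roots of $Q_kQ_k'$.
The function $\hat y_k$ depends only on the roots of the other types.
So the block of $d\Phi$ belonging to type $k$ is complex diagonal and invertible.
Hence $\sgn(f)$ is the sign of the Jacobian of the remaining equations, after solving for the roots of type $k$.
The same holds in the mutated seed.

The two sets of remaining equations coincide.
Indeed, at a root of $Q_l$ the function $\hat y_k$ has a pole if $B_{kl}>0$ and a zero if $B_{kl}<0$.
So $\hat y_l'/\hat y_l=\hat y_k^{[B_{kl}]_+}(1+\hat y_k)^{-B_{kl}}$ equals $1$ there.
\end{proof}

We can now state the main result.
For positive $y$, define $\eta_y\in M$ by $\eta_y(e_k)=d_k^{-1}\log y_k$.

\begin{theorem}\label{thm:main}
Let $B$ be skew-symmetrizable, fix $p_j$, $z_j$, $c$ and $\rho$, and let $\theta\in M$ be generic.
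There are an open cone containing $\theta$ and a number $R_0$ with the following property.
For almost every $y$ such that $\eta_y$ lies in this cone and $|\eta_y|>R_0$,
\[\sum_{f\ \mathrm{bounded}}\sgn(f)\,q^{\kappa(f)}=\text{the coefficient of $X^r$ in }\vartheta_{p_1,\theta}\cdots\vartheta_{p_s,\theta}.\]
If $r=0$, then every positive curve over such a point $y$ is bounded, and
\[\sum_f\sgn(f)\,q^{\kappa(f)}=\Tr(\vartheta_{p_1}\cdots\vartheta_{p_s}).\]
\end{theorem}

For $q=e^{4\pi^2i/\hbar}$ the last formula is \eqref{eq:intro}.
Taking $s=1$ gives all Laurent coefficients of the quantum theta functions.
Taking $s=2$ and $\theta$ close to $v(r)$ gives all structure constants.

\begin{corollary}
The seed-independent counts with $r=0$ and $s\in\{2,3\}$ determine the multiplication of quantum theta functions.
\end{corollary}
\begin{proof}
We argue as in \cite{Man21a}.
The trace $\Tr(\vartheta_p\vartheta_{-p'})$ equals $1$ for $p'=p$ and vanishes unless $p'\in p+N^+$.
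So the coefficients of $\vartheta_{p_1}\vartheta_{p_2}$ in the theta basis are determined recursively by the traces $\Tr(\vartheta_{p_1}\vartheta_{p_2}\vartheta_{-p'})$.
\end{proof}

\begin{remark}
Take $n=2$, $d_1=d_2=1$, $B_{21}=m>0$, a single puncture $z_1=0$ with $p_1=e_2$, and $c=ke_1$.
Then $\hat y_1=y_1z^{2m}$, so a curve is a choice of $k$ of the $m$ roots of $1+y_1z^{2m}$ in $\HH$.
All signs are positive, and the roots contribute $\frac{m-1}2,\frac{m-3}2,\ldots,\frac{1-m}2$ to $\kappa$.
For large $y_1$ the count is the Gaussian binomial coefficient, as in the quantum mutation of $X^{e_2}$.
In general the signs are needed, since quantum theta functions of skew-symmetrizable type can have negative coefficients \cite{CFM20}.
\end{remark}

\section{Counting positive curves}\label{sec:count}

We first count the solutions of a relaxed problem, in which particles of the same type may coincide.
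In Section~\ref{sec:exclusion} we remove these coincidences.

\subsection{Systems of particles}
Let $A$ be any system of degree $c$.
Say that $a\in A$ and $b\in A\sqcup J$ \emph{interact} if $\Omega(\gamma_a,\gamma_b)\ne0$.
Let $U_A\subset\HH^A$ be the set where interacting particles are distinct.
For $\eta\in\RR^A$, define $F_a:U_A\to\CC/2\pi i\delta_a\ZZ$ by
\[F_a(w)=\eta_a+\sum_b\Omega(\gamma_b,\gamma_a)\log\big((w_a-w_b)(w_a-\bar w_b)\big),\]
where $b$ runs over the particles and punctures interacting with $a$.
For $\phi\in(0,1)^A$ we study the equations
\begin{equation}\label{eq:system}
 F_a(w)=2\pi i\delta_a\phi_a\qquad(a\in A).
\end{equation}
If $\eta_a=\eta_y(\gamma_a)$ and $Q_k=\prod_{k(a)=k}(z-w_a)^{m_a}$, then $\exp(F_a/\delta_a)=\hat y_{k(a)}(w_a)$.
So for $\phi_a=\frac12$ the equations read $\hat y_{k(a)}(w_a)=-1$.

Put $\psi_{ab}=\frac1{2\pi}\arg\big((w_a-w_b)(w_a-\bar w_b)\big)\in\RR/\ZZ$.
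This is the hyperbolic angle used by Kontsevich \cite{Kon03}.
We have
\begin{equation}\label{eq:angles}
 \psi_{ab}-\psi_{ba}=\sigma(w_a,w_b)+\tfrac12,\qquad \psi_{jb}=0\quad(j\in J).
\end{equation}
Define $\kappa(w)$ by \eqref{eq:kappa}.
Summing the imaginary parts of \eqref{eq:system} shows that every solution satisfies
\begin{equation}\label{eq:quantized}
 \kappa(w)+\sum_a\delta_a\phi_a\in\tfrac1L\ZZ.
\end{equation}
Suppose the solutions with all $|w_a|<\rho$ form a compact set.
Then $\kappa$ splits this set into finitely many compact pieces.
We let $Z_A(\eta,\phi)$ be the sum over the pieces of $q^\kappa$ times the local degree of $F=(F_a)$ on the piece.

The next lemma will be used in two ways.
In the first, $\Lambda\subset N$ is the subgroup generated by the charges of the particles.
In the second, $\Lambda=\ZZ^A$, the charge $\gamma_a$ is read as a basis vector, and $\Omega$ is pulled back to $\ZZ^{A\sqcup J}$.

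\begin{lemma}\label{le:limit}
Let $\theta:\Lambda\to\RR$ be an injective homomorphism.
Consider sequences $R\to\infty$, $\eta$ and $w\in U_A$ with $\eta_a/R\to\theta(\gamma_a)$ and $\Re F_a(w)=0$.
Assume that $|w_a|\le\rho$ for all $a$, or that $r=0$.
Then the following hold along a subsequence.
\begin{enumerate}
 \item Each $w_a$ converges to a puncture.
 \item There is a constant $K$ such that $|w_a-w_b|\ge e^{-KR}$ whenever $a$ and $b$ interact.
 \item If $\Lambda=\ZZ^A$, there is a tropical curve for $\theta$ such that $-R^{-1}\log|(w_a-w_b)(w_a-\bar w_b)|\to\tau_S$ whenever $a$ and $b$ lie in different children of $S$. Each $w_a$ converges to the puncture of its tree.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix a non-principal ultrafilter, and let $\Gamma$ be the ordered vector space of real sequences modulo those which are $o(R)$ along it.
Identify $\RR$ with the multiples of the class of $R$, and call these elements \emph{finite}.
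After a negligible perturbation the points $w_a$ are distinct.
Let $D(a,b)\in\Gamma$ be the class of $-\log|(w_a-w_b)(w_a-\bar w_b)|$, and put $D(a,a)=\infty$.
The equations become
\begin{equation}\label{eq:gamma}
 \theta(\gamma_a)=\sum_{b\ne a}\Omega(\gamma_b,\gamma_a)D(a,b).
\end{equation}

The quantity $|w_a-\bar w_b|$ is within a factor of two of $|w_a-w_b|+\Im w_a$.
Hence $D(a,b)\ge\min(D(a,b'),D(b',b))$.
The sets $\{b:D(a,b)\ge\tau\}$, which we call \emph{clusters}, therefore form a tree.
For a cluster $S$ with $|S|\ge2$, let $\tau_S$ be the minimum of $D$ on $S$.
Choose any $a\in S$ and define a homomorphism $\Lambda\to\Gamma$ by
\[\xi_S=\theta+\sum_b\min(\tau_S,D(a,b))\,v(\gamma_b).\]
For a child $C$ of $S$ we have
\begin{equation}\label{eq:flow}
 \xi_C=\xi_S+(\tau_C-\tau_S)v(\gamma_C)\ \text{ if }|C|\ge2,\qquad \xi_S(\gamma_C)=0\ \text{ if }C\subset A.
\end{equation}
The second identity is the sum of \eqref{eq:gamma} over $a\in C$, in which the terms with $b\in C$ cancel.

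We have $D\ge0$.
This is clear if $w$ is bounded.
If $r=0$ and the top cluster had $\tau<0$, then it would have $\xi=\theta$ and a child $C$ without punctures, since $D(j,j')=0$.
This gives $\theta(\gamma_C)=0$, which is impossible.
For the same reason, every class of the relation $D>0$ contains a puncture, and then exactly one.
This proves (1).
We regard these classes as the children of a root with $\tau=0$ and $\xi=\theta$, and consider only clusters inside them.

Let $W_S\subset\Lambda\otimes\QQ$ be the kernel of $\xi_S$, and let $W_S^0=\{\mu\in W_S:\Omega(\mu,\gamma_S)=0\}$.
By \eqref{eq:flow}, a child $C$ has $W_C^0=\{\mu\in W_S:\Omega(\mu,\gamma_C)=0\}$.
We claim that $W_S^0=0$ if $S$ contains a puncture, and $W_S^0=\QQ\gamma_S$ otherwise.
This holds for the children of the root, and we argue by descent.
\begin{itemize}
 \item Suppose $S$ contains a puncture. Then $\dim W_S\le1$. So the puncture-free children have charges proportional to one vector $\mu$ spanning $W_S$, and $\Omega(\mu,\gamma_S)\ne0$. The remaining child has charge in $\gamma_S+\QQ\mu$. The claim follows for all children.
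 \item Suppose $S\subset A$. Then either $W_S=\QQ\gamma_S$, or $W_S$ is a plane on which $\Omega$ is non-degenerate. The charges of the children lie in $W_S$, so the claim follows in both cases.
\end{itemize}

Call $S$ \emph{bent} if it has a child $C\subset A$ with $\Omega(\gamma_C,\gamma_S)\ne0$.
By the above, if $S$ is not bent then it contains no puncture, and the charges of its children are positive multiples of $\gamma_S$.
Let $S$ be bent, and let $P$ be its nearest bent ancestor or the root.
Then $\xi_S=\xi_P+\ell\,v(\gamma_S)$, where $\ell$ is a positive combination of the increments of $\tau$ from $P$ to $S$.
The equation $\xi_S(\gamma_C)=0$ shows inductively that $\ell$, $\xi_S$ and $\tau_S$ are finite.
If $a$ and $b$ interact and $D(a,b)>0$, then the smallest cluster containing both is bent or has a bent descendant.
So $D(a,b)$ is finite, which proves (2).

If $\Lambda=\ZZ^A$, disjoint subsets of $A$ have linearly independent charges.
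The bounds on $\dim W_S$ then show that every cluster with $|S|\ge2$ has exactly two children and is bent.
Now \eqref{eq:gamma} is \eqref{eq:tropical}, which proves (3).
\end{proof}

Fix a generic $\theta\in M$.
For $\varepsilon,R_0>0$, let $\cP$ be the connected set of pairs $(\eta,\phi)$ such that $\phi\in[\frac14,\frac34]^A$ and, for some $R>R_0$, we have $|\eta_a-R\theta(\gamma_a)|<\varepsilon R$ for all $a$.

\begin{proposition}\label{prop:invariance}
For $\varepsilon$ small and $R_0$ large, the solutions of \eqref{eq:system} with all $|w_a|<\rho$ form a proper family over $\cP$, and $q^{\sum_a\delta_a\phi_a}Z_A(\eta,\phi)$ is constant on $\cP$.
If $r=0$, there are no other solutions.
\end{proposition}
\begin{proof}
Apply Lemma~\ref{le:limit} to a sequence of counterexamples with $\varepsilon\to0$ and $R_0\to\infty$.
We obtain $\varepsilon$, $R_0$, $K$ and $\rho'<\rho$ such that every solution with all $|w_a|\le\rho$ has $|w_a|\le\rho'$, and has $|w_a-w_b|\ge e^{-KR}$ for interacting pairs.
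For $r=0$ this applies to all solutions.

If $\Im w_a$ were very small compared with $|w_a-w_b|$ for every $b$ interacting with $a$, then all these $\psi_{ab}$ would be close to $0$.
This contradicts $\phi_a\in[\frac14,\frac34]$.
So $\Im w_a$ is bounded below by a constant times $e^{-KR}$, and the family is proper.
The constancy follows from \eqref{eq:quantized} and the homotopy invariance of the degree.
\end{proof}

\subsection{The tropical limit}
The next proposition is a correspondence theorem in the spirit of \cite{Mik17,Blo21}.
The particles here are not real, and several real configurations contribute to each tropical vertex.

\begin{proposition}\label{prop:count}
Let $\theta_A\in\RR^A$ be generic and within $\varepsilon$ of $(\theta(\gamma_a))_a$.
Then on $\cP$ we have
\[Z_A(\eta,\phi)=\Trop(A,\theta_A)\prod_{a\in A}\frac{q^{-\delta_a\phi_a}}{1-q^{-\delta_a}}.\]
\end{proposition}
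\begin{proof}
By Proposition~\ref{prop:invariance} we may take $\eta=R\theta_A$ with $R\to\infty$.
We may also assume that $1$ and the $\phi_a$ are linearly independent over $\QQ$, so that
\begin{equation}\label{eq:irrational}
 \sum_{a\in C}\delta_a\phi_a\notin\QQ\qquad\text{for }\emptyset\ne C\subset A.
\end{equation}

\medskip\noindent\emph{Step 1: the shape of a solution.}
Take a sequence of solutions with $R\to\infty$, and pass to subsequences as needed.
Lemma~\ref{le:limit} gives a tropical curve.
Measuring diameters by the points $w_a$, we have $\diam C/\diam S\to0$ for each child $C$ of a vertex $S$.
Say that $C$ \emph{floats} if $\Im w_a/\diam S$ stays bounded below for $a\in C$, and is \emph{grounded} if this ratio tends to zero.
Sets containing a puncture are grounded, and the children of a floating vertex float.

We claim that a grounded $C\subset A$ is not a leaf, and satisfies $\Im w_a=O(\diam C)$.
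Indeed, $\psi_{ab}\to0$ for $a\in C$ and $b\notin C$.
If the claim failed, we would also have $\sigma(w_a,w_b)\to0$ for $a,b\in C$.
Summing the imaginary parts of \eqref{eq:system} over $C$ and using \eqref{eq:angles} would then contradict \eqref{eq:irrational}.

By a \emph{pattern} on a tropical curve we mean a collection of puncture-free vertices and leaves, declared to float, which contains every particle and is closed under passing to children.
We have shown that the sequence determines a pattern.

\medskip\noindent\emph{Step 2: reduction to a model.}
Fix a tropical curve and a pattern.
Order the children of each vertex $S$ so that $S'$ contains no puncture, and so that $S'$ floats if either child does.
Define centers by $o_b=w_b$ for a leaf, by $o_S=\Re o_{S''}$ if $S$ is grounded and $S''$ floats, and by $o_S=o_{S''}$ otherwise.
Grounded sets have real centers.
Put $\zeta_S=o_{S'}-o_S$, and put $h_S=\Im o_{S''}$ if $S$ is grounded and both children float.

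The $\zeta_S$ and $h_S$ are real affine coordinates on $\CC^A$, with $\zeta_S$ complex if $S'$ floats and real otherwise.
Varying $\zeta_S$ translates the points of $S'$, and varying $h_S$ translates the points of $S''$ vertically.
Write the coordinates at $S$ as $e^{-\lambda_S}$ times a unit vector, which we call the \emph{shape} of $S$.
We allow the shapes for which $o_{S'}\ne o_{S''}$ and for which the floating children of a grounded $S$ have centers in $\HH$.
By Step 1, the shapes of our sequence converge to allowed shapes, and $\lambda_S$ and its increments from parent to child tend to infinity.

For a child $C$ of $S$ put
\[L_{S,C}=\begin{cases}\log\big((o_C-o_{C^*})(o_C-\bar o_{C^*})\big)&\text{if $S$ is grounded,}\\ \log\big((o_C-o_{C^*})\,2i\Im o_{\hat S}\big)&\text{if $S$ floats,}\end{cases}\]
where $\hat S$ is the largest floating vertex containing $S$.
For a particle $a$ in the $j$-th tree, define
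\[F_a^0=\eta_a+\sum_{j'\ne j}\Omega(r_{j'},\gamma_a)\log|z_j-z_{j'}|^2+\sum_{S\ni a}\Omega(\gamma_{C^*},\gamma_a)L_{S,C},\]
with $C$ the child of $S$ containing $a$.
The difference $F_a-F_a^0$ is a smooth function of the shapes, of the ratios $e^{\lambda_S-\lambda_C}$, and of $e^{-\lambda_S}$ for the top vertices.
It vanishes when these ratios and exponentials vanish.

The angle $\alpha_{S,C}=\frac1{2\pi}\Im L_{S,C}\in\RR/\ZZ$ depends only on the shapes.
Up to a function of the shapes, $-\Re L_{S,C}$ is $2\lambda_S$ for grounded $S$.
For floating $S$ it is $\lambda_S+\lambda_P$, where $P$ is the parent of $\hat S$.
So the imaginary parts of the model equations $F_a^0=2\pi i\delta_a\phi_a$ involve only the shapes, and the real parts are \eqref{eq:tropical} with a bounded shift.
Each solution of the imaginary equations thus extends uniquely to a solution $\lambda=R\lambda^0+\lambda^1$.
Here $\lambda^0,\lambda^1$ are independent of $R$, and $\lambda^0$ is positive and strictly increasing from parent to child, because $\tau$ is.

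After translating $\lambda$ by $R\lambda^0$, the map $F^0$ is independent of $R$, and $F\to F^0$ in $C^1$ on compact sets.
We will see that the model solutions are non-degenerate and finite in number.
So for large $R$ there is exactly one true solution near each of them, with the same sign.
There are no others, since every sequence of true solutions subconverges to a model solution.
By \eqref{eq:quantized}, the index of the true solution equals its limit
\[\frac12\sum_{j<j'}\Omega(r_j,r_{j'})+\sum_S\kappa_S,\qquad
 \kappa_S=\begin{cases}\Omega(\gamma_{S'},\gamma_{S''})\,\sigma(o_{S'},o_{S''})&\text{if $S$ is grounded,}\\0&\text{if $S$ floats.}\end{cases}\]

\medskip\noindent\emph{Step 3: signs.}
The Jacobian of $F^0$ has the sign of the determinant, in any real basis of $\CC^A$, of the bilinear form $(\dot w,\dot w')\mapsto\Re\sum_a\overline{\dot w_a'}\,dF_a^0(\dot w)$.
Use the basis given by the coordinates of Step 2, and write $F_C^0=\sum_{a\in C}F_a^0$.
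Then $\Re\zeta_S$, $\Im\zeta_S$ and $h_S$ are paired with $\Re F_{S'}^0$, $\Im F_{S'}^0$ and $\Im F_{S''}^0$ respectively.

The vertices inside $C$ contribute zero to $\Re F_C^0$.
If $C$ floats, they contribute a constant to $\Im F_C^0$.
So the functions paired with the coordinates at $S$ depend only on the coordinates at $S$ and its ancestors, and the matrix is block triangular.
Put $m=\Omega(\gamma_{S''},\gamma_{S'})$ and drop the subscript $S$.
The diagonal block at $S$ is the derivative of one of the following maps.
\begin{itemize}
 \item If $S$ floats, or if exactly one child floats, it is $m\log\zeta$ or $2m\log\zeta$. This is holomorphic, so the sign is $+1$.
 \item If neither child floats, it is $2m\log|\zeta|$. The sign is $\sgn(m\zeta)=\sgn\kappa_S$.
 \item If $S$ is grounded and both children float, it is
 \[(\zeta,h)\mapsto\Big(m\log(\zeta^2+h^2),\ -m\arg\big((ih-\zeta)(ih-\bar\zeta)\big)\Big).\]
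 The first component is holomorphic in $\zeta$. Along its level sets, the second has derivative $2m\Re\zeta/|\zeta|^2$ in $h$. The sign is $\sgn(m\Re\zeta)=\sgn\kappa_S$.
\end{itemize}
In the last case $\Re\zeta\ne0$.
Otherwise $\alpha_{S,S'}\in\frac12\ZZ$, and summing the imaginary equations over $S'$ would contradict \eqref{eq:irrational}.

\medskip\noindent\emph{Step 4: weights.}
The imaginary equations are
\[\sum_{S\ni a}\Omega(\gamma_{C^*},\gamma_a)\,\alpha_{S,C}\in\delta_a(\phi_a+\ZZ).\]
Here $\alpha_{S,C}=0$ if $C$ is grounded, and $\alpha_{S,S''}=\alpha_{S,S'}-\frac12$ if $S$ floats.

Suppose $C$ floats, and let the vertices above $C$ contribute $u_a\in\RR$ to the equation of $a\in C$.
We claim that the number of solutions for the shapes inside $C$ is a function $\nu_C(u)$ of $u=\sum_au_a$ alone.
For a leaf, $\nu_a$ is the indicator function of $\delta_a(\phi_a+\ZZ)$.
For a floating vertex $S$ the shape is given by $\alpha_{S,S'}\in\RR/\ZZ$, and induction gives
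\begin{equation}\label{eq:convolution}
 \nu_S(u)=\sum_{u'\in\RR/m\ZZ}\nu_{S'}(u')\,\nu_{S''}(u-u'+m/2),\qquad m=m_S.
\end{equation}
Each $\nu_C$ has discrete support, contained in $\sum_{a\in C}\delta_a\phi_a+\QQ$, and has period $\delta_a$ for every $a\in C$.
In particular, $\nu_{S'}$, $\nu_{S''}$ and $\nu_S$ have period $m_S$.
Put
\[G_C=\sum_{u>0}\nu_C(u)q^{-u},\]
and put $G_C=0$ if $C$ contains a puncture.

If $C$ is grounded, the equations of its particles involve only the vertices inside $C$.
Let $H_C$ be the sum, over all patterns and solutions inside a grounded $C$, of the product of the signs and the factors $q^{\kappa_S}$.
Thus $H_C=0$ for a particle and $H_C=1$ for a puncture.
We claim that
\begin{equation}\label{eq:recursion}
 G_S+H_S=[m_S]_q\,(G_{S'}+H_{S'})(G_{S''}+H_{S''}).
\end{equation}
Write $m=m_S$, and split $H_S$ according to which children float.

If neither child floats, there are two shapes, with $\kappa_S=\pm m/2$ and sign $\pm1$.
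They contribute $[m]_qH_{S'}H_{S''}$.

If only the child $C$ floats, the shape is given by $\alpha_{S,C}\in(0,1)$.
Let $u\in(0,m)$ be congruent to $\Omega(\gamma_{C^*},\gamma_C)\alpha_{S,C}$ modulo $m$.
Then $\kappa_S=m/2-u$, and the contribution is
\[H_{C^*}\sum_{0<u<m}\nu_C(u)q^{m/2-u}=[m]_qG_CH_{C^*}.\]

Finally suppose that both children float.
The signs do not depend on their order, so we may assume $\Omega(\gamma_{S''},\gamma_{S'})=m$.
After a real translation and a scaling, $o_{S'}=e^{i\beta'}$ and $o_{S''}=e^{i\beta''}$ with distinct $\beta',\beta''\in(0,\pi)$.
Then $\sigma(o_{S'},o_{S''})=(\beta'-\beta'')/2\pi$.
Since $(e^{i\beta'}-e^{i\beta''})(e^{i\beta'}-e^{-i\beta''})=2e^{i\beta'}(\cos\beta'-\cos\beta'')$, we have
\[2\pi(\alpha_{S,S'},\alpha_{S,S''})=\begin{cases}(\beta',\beta''+\pi)&\text{if }\beta'<\beta'',\\(\beta'+\pi,\beta'')&\text{if }\beta'>\beta''.\end{cases}\]
Put $u'=m\alpha_{S,S'}$, $u''=m(1-\alpha_{S,S''})$ and $u=u'+u''-m/2$.
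The shapes correspond bijectively to the points $(u',u'')\in(0,m)^2$ with $u<0$ or $u>m$.
In the first case $\kappa_S=-u$ and the sign is $+1$.
In the second case $\kappa_S=m-u$ and the sign is $-1$.
The number of solutions inside the children is $\nu_{S'}(u')\nu_{S''}(u'')$.

On the other hand, let $\bar u\in(0,m)$ be the residue of $u$ modulo $m$.
By \eqref{eq:convolution},
\[[m]_qG_{S'}G_{S''}-G_S=\sum_{0<u',u''<m}\nu_{S'}(u')\nu_{S''}(u'')\,\frac{q^{-u}-q^{-\bar u}}{1-q^{-m}}.\]
The fraction equals $q^{-u}$ for $u<0$, zero for $0<u<m$, and $-q^{m-u}$ for $u>m$.
So the shapes with two floating children contribute exactly $[m]_qG_{S'}G_{S''}-G_S$.
This proves \eqref{eq:recursion}.

The top of each tree contains a puncture, so $G=0$ there.
By \eqref{eq:recursion}, the tropical curve contributes its weight times $\prod_aG_a$, and $G_a=q^{-\delta_a\phi_a}/(1-q^{-\delta_a})$.
\end{proof}

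\subsection{Coincident particles}\label{sec:exclusion}
It remains to pass from the relaxed problem to curves.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
There are finitely many systems of degree $c$.
Choose the cone and $R_0$ so that Propositions~\ref{prop:invariance} and~\ref{prop:count} apply to all of them with $\eta_a=\eta_y(\gamma_a)$ and $\phi_a=\frac12$.
Then
\begin{equation}\label{eq:relaxed}
 Z_A=\Trop(A,\theta_A)\prod_{a\in A}[\delta_a]_q^{-1},
\end{equation}
and for $r=0$ all solutions are bounded.

Put $g_k=1+\hat y_k$.
For $w\in U_A$, this function of $z$ is holomorphic near the particles of type $k$.
The number $Z_A$ is the $q$-weighted degree of $w\mapsto(g_{k(a)}(w_a))_a$ on the region $|w_a|<\rho$.
Order $A$, and let $I\subset A$ be an initial segment.
If $b_1,b_2,\ldots$ are the particles of type $k$ in $I$, replace their components by the divided differences
\[g_k[w_{b_1}],\quad g_k[w_{b_1},w_{b_2}],\quad\ldots\]
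The new map is smooth on $U_A$, and its zero set is a closed subset of the old one.
Let $Z_A^I$ be its $q$-weighted degree.

Let $a$ be the first particle outside $I$, of type $k$, and let $b_1,\ldots,b_l$ be the particles of that type in $I$.
By Newton's interpolation formula, $g_k(w_a)$ equals
\[g_k[w_{b_1},\ldots,w_{b_l},w_a]\prod_{i=1}^l(w_a-w_{b_i})\]
plus a combination of the earlier components.
Removing that combination is a homotopy which preserves the zero set.
The degree is additive when one complex component is a product, as one sees by shifting the factors and the other components by small general constants.
The factor $w_a-w_b$ gives the degree of the remaining components on the diagonal $w_a=w_b$.
This is the problem for the system $A/(a=b)$, in which $a$ is merged into $b$ and the charges are added.
Hence
\[Z_A^I=Z_A^{I\cup\{a\}}+\sum_{i=1}^lZ^I_{A/(a=b_i)}.\]

Iterating gives $Z_A=\sum_\Pi Z_{A/\Pi}^{A/\Pi}$, where $\Pi$ runs over the partitions of $A$ into blocks of constant type.
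M\"obius inversion on the lattice of partitions gives
\[Z_A^A=\sum_\Pi Z_{A/\Pi}\prod_{C\in\Pi}(-1)^{|C|-1}(|C|-1)!.\]

Now take $A=A_c$.
The zeros defining $Z_A^A$ are the orderings of the roots of the bounded admissible tuples.
For almost every $y$, Lemma~\ref{le:generic} identifies these with the bounded positive curves, and their roots are distinct.
At distinct roots the divided differences are obtained from $\Phi$ by an invertible complex triangular matrix.
So the local degree is $\sgn(f)$, and
\[Z_{A_c}^{A_c}=\Big(\prod_kc_k!\Big)\sum_{f\ \mathrm{bounded}}\sgn(f)\,q^{\kappa(f)}.\]
A system $A$ of degree $c$ arises from exactly $\prod_kc_k!\big/\big(|\Aut A|\prod_am_a!\big)$ partitions of $A_c$.
Therefore
\[\sum_{f\ \mathrm{bounded}}\sgn(f)\,q^{\kappa(f)}=\sum_A\frac{Z_A}{|\Aut A|}\prod_{a\in A}\frac{(-1)^{m_a-1}}{m_a}.\]
By \eqref{eq:relaxed} and Proposition~\ref{prop:mandel}, this is the coefficient of $X^r$ in $\vartheta_{p_1,\theta}\cdots\vartheta_{p_s,\theta}$.
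\end{proof}

\end{document}
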